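\documentclass[12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsthm,enumerate,amsfonts,amssymb}

\title{The number of zeros of the reflected stochastic heat equation and of Bessel SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bW}{\mathbf W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We consider the stochastic heat equation on an interval whose invariant measure is the Bessel bridge of dimension $\delta\geq2$. We prove that times at which the solution has $k$ zeros exist if and only if $k(\delta-2)<4$, and that they then form a set of Hausdorff dimension $1-k(\delta-2)/4$. This settles the cases left open by Dalang, Mueller and Zambotti, including the critical ones. In particular the equation with reflection has at most three simultaneous zeros, and the equation with drift $cu^{-3}$, $c>0$, hits zero if and only if $c<15/8$. For $2\leq\delta<3$, where the drift is attractive and not integrable, we prove strong existence and pathwise uniqueness at equilibrium. For $\delta=2$ there are times with infinitely many zeros.
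\end{abstract}

\section{Introduction}

The aim of this paper is to determine how many zeros can occur at the same time in the solution $u=u_t(\theta)\geq 0$, $t\geq0$, $\theta\in[0,1]$, of the Bessel SPDE
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac12\,\frac{\partial^2u}{\partial\theta^2}+\frac{c}{u^3}+\xi,
\qquad c=c_\delta:=\frac{(\delta-1)(\delta-3)}8,
\end{equation}
where $\xi$ is a space-time white noise and $u_t(0)=u_t(1)=a\geq0$.

This equation describes a random interface above a wall, and its invariant measure is the law of the Bessel bridge of dimension $\delta$. For $\delta>3$ it is well posed as it stands, see \cite{za03}. For $\delta=3$ the drift is replaced by a reflection at $0$ and one obtains the equation of Nualart and Pardoux, see \cite{np} and \cite{za01}. The exponent $3$ separates the singular drifts which keep the solution positive from those which do not: see \cite{mu} and \cite{mp}. We refer to \cite{za17} for a survey.

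At a fixed time the solution has no zeros in $(0,1)$, but it may have some at exceptional times. Let $\zeta$ be the supremum over $t>0$ of the number of these zeros. In \cite{dmz} Dalang, Mueller and Zambotti proved that almost surely
\begin{equation}\label{old}
\zeta\leq\frac4{\delta-2},\qquad\delta\geq3.
\end{equation}
They also proved that, with positive probability, $\zeta\geq1$ if $3\leq\delta\leq5$ and $\zeta\geq3$ if $\delta=3$. This left open whether the reflected equation can have four zeros, whether two zeros occur for $3<\delta\leq4$, and whether $0$ is hit at all for $5<\delta\leq6$.

There are two separate difficulties. The lower bounds of \cite{dmz} come from Gaussian strings in $\mathbb R^\delta$, and this needs an integer dimension. Moreover the cases in which $4/(\delta-2)$ is an integer are critical, and a covering argument does not decide them. For Gaussian strings, polarity of points in the critical dimension $6$ was proved in \cite{dmx}, but $u$ is not the modulus of such a string.

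Less is known for $\delta<3$. Elad Altman and Zambotti \cite{eaz} found that the drift must then be renormalized by terms carried by $\{u=0\}$. Stationary weak solutions were constructed for $\delta=1$ in \cite{eaz} and for $\delta=2$ in \cite{ea}; see also the recent discussion in \cite{gr}. The drift is no longer dissipative, and pathwise uniqueness is one of the open problems of \cite{eaz}. Another is the extension of (\ref{old}), whose form suggests a transition at $\delta=2$.

In this paper we compute $\zeta$ for every $\delta\geq2$, together with the Hausdorff dimension of the sets of exceptional times: see Theorems \ref{main2} and \ref{main3}. For $2\leq\delta<3$ we first show that there is exactly one process which satisfies (\ref{spde}) away from its zeros and has the Bessel bridge as its law at all times. This process is a function of the initial condition and of the noise: see Theorem \ref{main1}.

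The method has points in common with Zambotti's integration by parts formula for the reflecting Brownian motion \cite{za05}. There, a singular functional living on the zeros of the path is shown to be continuous on the domain of the Dirichlet form of the $L^2$-gradient. This follows from a bound on $\|P_tG_\epsilon\|^2$ which is integrable at $t=0$ and uniform in the regularization $G_\epsilon$. We prove such a bound for functionals living on paths with $k$ zeros, and we read it as an estimate on the correlations of the exceptional times. The Gaussian semigroup of \cite{za05} is not available here, so we remove the zeros one scale at a time. For the converse we use the functionals $\int h\,\varphi(z)\,d\theta$, whose gradients $h\,\varphi'(z)$ are the vector fields of \cite{za05}. A singular choice of $\varphi$ detects the zeros with no logarithmic loss, and this decides the critical cases.

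\medskip\noindent
Let us explain why our range ends at $\delta=2$. Since $8c_\delta=(\delta-2)^2-1$, the map $\delta\mapsto c_\delta$ is increasing on $[2,\infty)$ and $c_\delta=c_{4-\delta}$. Away from the zeros, the equation of dimension $\delta<2$ is therefore the equation of dimension $4-\delta$, and our construction, which selects the largest solution, does not apply to it. On the other hand there is nothing to count for $\delta<2$, since the Bessel bridge itself can then have infinitely many zeros.

\section{Main results}

We fix $\delta\geq2$ and $a\geq0$, and we write $c=c_\delta$ and $\cL:=\partial_t-\frac12\partial_\theta^2$. We denote by $\mu=\mu_a$ the law of the Bessel bridge of dimension $\delta$ from $a$ to $a$ over $[0,1]$. Initial conditions are continuous functions $x\geq0$ on $[0,1]$ equal to $a$ at both ends.

By a \emph{local solution} we mean a random continuous function $v\geq0$ on $[0,\infty)\times[0,1]$, with $v_t(0)=v_t(1)=a$, such that almost surely
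\[
\cL v=c\,v^{-3}+\xi\qquad\text{on }\{(t,\theta)\in(0,\infty)\times(0,1):v_t(\theta)>0\}
\]
in the sense of distributions. Nothing is prescribed on the zero set, and $v$ need not be adapted.

For $\eps>0$ we denote by $u^\eps$ the solution of the equation with reflection at level $\eps$:
\begin{equation}\label{refl}
\left\{\begin{array}{l}
\cL u^\eps=c\,(u^\eps)^{-3}+\eta^\eps+\xi,\qquad u^\eps\geq\eps,\\[4pt]
u^\eps_0=x\vee\eps,\qquad u_t^\eps(0)=u_t^\eps(1)=a\vee\eps,
\end{array}\right.
\end{equation}
where $\eta^\eps$ is a non-negative measure carried by $\{u^\eps=\eps\}$. The drift is bounded and Lipschitz on $[\eps,\infty)$, so that (\ref{refl}) has a unique continuous strong solution, see \cite{np} and \cite{za02}. Our first result is the following.

\begin{theorem}\label{main1}
Let $\delta\geq2$. In {\rm(i)} and {\rm(ii)} the initial condition is a random variable $X$ with law $\mu$, independent of $\xi$.
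\begin{enumerate}[\rm(i)]
\item Almost surely, as $\eps\downarrow0$, $u^\eps$ decreases locally uniformly to a local solution $u$ with $u_0=X$. This solution is adapted to the filtration generated by $X$ and $\xi$, and it is a stationary, reversible and ergodic Markov process.
\item Every local solution $v$ with $v_0=X$ satisfies $v\leq u$ almost surely. If $v_t$ has law $\mu$ for all $t$, then $v=u$ almost surely.
\item If instead the initial condition $x$ is deterministic and $\min x>0$, then $u^\eps$ again decreases locally uniformly to the largest local solution starting from $x$.
\end{enumerate}
\end{theorem}

Reflection and renormalization act only on $\{u=0\}$. Hence (ii) gives pathwise uniqueness among continuous solutions with marginal $\mu$ for any formulation of the Bessel SPDE, in particular for those of \cite{eaz} and \cite{ea}. We do not construct the local times which appear in the formulation of \cite{eaz}.

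For $\delta\geq3$ and an arbitrary initial condition, we call \emph{classical} the solution of \cite{np} and \cite{za03}. It is a local solution. Moreover $cu^{-3}$, read as $0$ if $c=0$, is locally integrable, and $\cL u\geq cu^{-3}+\xi$ on the whole of $(0,\infty)\times(0,1)$.

We turn to the zeros. For $k\geq1$ we set
\[
\cT_k:=\{t>0: u_t\text{ has at least $k$ zeros in }(0,1)\},\qquad
\beta=\beta_k:=\frac{k(\delta-2)}4,
\]
and we write $\dim$ for the Hausdorff dimension.

\begin{theorem}\label{main2}
Let $u$ be one of the solutions of Theorem \ref{main1} {\rm(i)} or {\rm(iii)}, or let $\delta\geq3$ and let $u$ be the classical solution with any initial condition. Then almost surely, for all $k\geq1$:
\[
\cT_k=\emptyset\quad\text{if }\beta_k\geq1,\qquad\qquad
\dim\cT_k=1-\beta_k\quad\text{if }\beta_k<1.
\]
\end{theorem}

\begin{corollary}
If $\delta>2$, then almost surely $\zeta=\lceil4/(\delta-2)\rceil-1$. In particular $\zeta=3$ for the equation with reflection, and for $c>0$ the solution of (\ref{spde}) hits $0$ inside $(0,1)$ at a positive time if and only if $c<15/8$.
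\end{corollary}

For $\delta=2$, Theorem \ref{main2} shows that the number of zeros is unbounded. In fact more is true.

\begin{theorem}\label{main3}
Let $\delta=2$ and let $u$ be as in Theorem \ref{main1} {\rm(i)} or {\rm(iii)}. Almost surely there are times $t>0$ at which $u_t$ has infinitely many zeros in $[1/4,3/4]$.
\end{theorem}

The exponent $\beta$ can be guessed as follows. In a window of length $r$ the solution fluctuates by $\sqrt r$, and it is renewed in a time $r^2$. A given window lies below $\sqrt r$ with probability $r^{\delta/2}$, and there are $1/r$ windows. Therefore $k$ distant low windows exist with probability $r^{2\beta}$, and a unit of time offers $r^{-2}$ trials. If $\beta=1$, the expected number of successes is of order one at every scale. We shall see that the corresponding test functions then have bounded energy, and that an average over many scales has small energy.

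\medskip
The plan is as follows. Section 3 contains estimates on Bessel bridges and the construction of the test functions. In section 4 we collect the tools concerning (\ref{refl}). Theorems \ref{main1} and \ref{main2} are proved in section 5, except for Lemma \ref{key}, which is the object of section 6. Theorem \ref{main3} is proved in section 7.

We set $H:=L^2(0,1)$, with norm $\|\cdot\|$ and scalar product $\langle\cdot,\cdot\rangle$. The space $C^1_b(H)$ consists of the bounded functions on $H$ with bounded and continuous Fr\'echet gradient $\nabla F$. The letter $C$ stands for a finite constant which may vary from one occurrence to the next.

\section{Bessel bridges and test functions}

We recall some classical facts, see Chapter XI of \cite{ry}. Let $p_t(x,y)$ be the transition density of the Bessel process with respect to $m(dy):=y^{\delta-1}dy$. It is symmetric, continuous and positive on $[0,\infty)^2$, and
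\begin{equation}\label{heat}
p_t(x,y)\leq Ct^{-\delta/2},\qquad p_t(0,y)=C_\delta\,t^{-\delta/2}e^{-y^2/2t}.
\end{equation}
Let $\bP^t_{x,y}$ and $\bW^t_{x,y}$ be the laws of the Bessel and Brownian bridges of duration $t$, and let $\gamma_t$ be the centered Gaussian density with variance $t$. Since $\delta\geq2$, we have for $x,y>0$:
\begin{equation}\label{ac}
(xy)^{\frac{\delta-1}2}p_t(x,y)\,\bP^t_{x,y}(dz)
=1_{(\min z>0)}\,e^{-c\int_0^tz^{-2}}\,\gamma_t(x-y)\,\bW^t_{x,y}(dz).
\end{equation}

If $z$ is a Bessel process started at $x$, then $z-x$ lies between the driving Brownian motion and the Bessel process started at $0$. Hence, uniformly in $x\geq0$,
\begin{equation}\label{incr}
\bP_x\Big(\sup_{s\leq t}|z_s-x|\geq y\Big)\leq C_p\,(\sqrt t/y)^p,\qquad p\geq1.
\end{equation}
On $[0,2/3]$ the bridge has a bounded density with respect to the process, by (\ref{heat}). Using also time reversal we get, uniformly for bounded $a$,
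\begin{equation}\label{space}
\int|z_\theta-z_{\theta'}|^p\,\mu_a(dz)\leq C_p\,|\theta-\theta'|^{p/2}.
\end{equation}
The measure $\mu_a$ is weakly continuous in $a\geq0$. It is also stochastically increasing in $a$: given two independent bridges, let the upper one follow the lower one between their first and last meeting times.

Let $\bQ$ be the $\sigma$-finite law of the Bessel process with initial measure $m$. It is stationary and reversible. Let $I_1,\dots,I_k$ be disjoint closed intervals in $(0,1)$, and let $g_0,\dots,g_k$ be the lengths of the components of their complement. By (\ref{heat}) and the Markov property, if $\Psi_i\geq0$ depends only on the path in $I_i$, then
\begin{equation}\label{prod}
\int\prod_{i=1}^k\Psi_i\,d\mu\leq\frac1{p_1(a,a)}\,\prod_{i=0}^k\big(Cg_i^{-\delta/2}\big)\,\prod_{i=1}^k\bQ[\Psi_i].
\end{equation}

\begin{lemma}\label{occ}
Let $I\subset[0,1]$ be a closed interval, $\ell>0$ and $T:=\int_I1_{(z_\theta\leq\ell)}\,d\theta$. Then
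\[
\bQ[T]\leq C|I|\,\ell^\delta,\qquad
\bQ[T^2]\leq C|I|\,\ell^{\delta+2}\,(1+|\ln\ell|),
\]
and, if $\ell\leq1$, $\bQ(\min_Iz\leq\ell)\leq C\ell^{\delta-2}$.
\end{lemma}

\begin{proof}
The first bound follows from stationarity. By (\ref{heat}) we have $\bP_x(z_s\leq\ell)\leq C\min(1,\ell^2/s)$, and integration over $s\in[0,1]$ gives the second. By (\ref{incr}) there is $b\in(0,1]$ such that, after its first visit to $[0,\ell]$ in $I$, the process stays below $2\ell$ for a time $b\ell^2$ with probability at least $1/2$. Hence $\frac b2\,\ell^2\,\bQ(\min_Iz\leq\ell)\leq2\,m([0,2\ell])$.
\end{proof}

From now on the intervals $I_i$ have positive length. Let $g:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1/2,1/2]$ and to $0$ outside $(-1,1)$. For $r\in(0,1)$ and $z\in H$ we set
\[
\varphi_r(x):=\frac{g(x)}{(x^2+r^3)^2},\qquad
\Phi_{r,i}(z):=\frac1r\int_{I_i}\varphi_r\Big(\frac{z_\theta}{\sqrt r}\Big)\,d\theta,
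\]
\[
F_{r,i}:=1-g(\Phi_{r,i}),\qquad F_r:=\prod_{i=1}^kF_{r,i}.
\]
Since $\varphi_r\in C_c^\infty(\mathbb R)$, these functionals belong to $C^1_b(H)$, and
\[
\nabla\Phi_{r,i}(z)=r^{-3/2}\,1_{I_i}\,\varphi_r'(z/\sqrt r).
\]
Both $F_{r,i}$ and $\nabla F_{r,i}$ vanish on $\{\min_{I_i}z\geq\sqrt r\}$.

\begin{proposition}\label{test}
If $z$ is H\"older continuous of order $1/3$ and has a zero in each $I_i$, then $F_r(z)=1$ for all small $r$. Moreover, for $r\leq\min_i|I_i|$:
\begin{equation}\label{energy}
\int F_r^2\,d\mu\leq Cr^{2\beta},\qquad\int\|\nabla F_r\|^2\,d\mu\leq Cr^{2\beta-2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $M$ be the H\"older constant of $z$. For small $r$ we have $|z|/\sqrt r\leq Mr^{3/2}\leq1/2$ on a subinterval of $I_i$ of length $r^6$. Hence $\Phi_{r,i}(z)\geq r^{-1}(M^2+1)^{-2}$, which gives the first claim.

By (\ref{prod}) and the Leibniz rule, (\ref{energy}) follows from
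\[
\bQ[F_{r,i}^2]\leq Cr^{\delta/2-1},\qquad\bQ\big[\|\nabla F_{r,i}\|^2\big]\leq Cr^{\delta/2-3}.
\]
The first of these bounds is contained in Lemma \ref{occ}. For the second we write
\[
\|\nabla F_{r,i}\|^2\leq\frac C{r^3}\int_{I_i}\varphi_r'(z_\theta/\sqrt r)^2\,1_{(\Phi_{r,i}<1)}\,d\theta.
\]
Since $m([0,\sqrt r])\leq r^{\delta/2}$, it is enough to prove that
\begin{equation}\label{spike}
\varphi_r'(x)^2\ \bQ\big(\Phi_{r,i}<1\,\big|\,z_\theta=x\sqrt r\big)\leq C,\qquad x\in[0,1],\ \theta\in I_i.
\end{equation}
Set $y:=(x^2+r^3)^{1/2}$. Then $|\varphi_r'(x)|\leq Cy^{-5}$, so we can suppose $y<1/16$. One of the two intervals of length $4y^3r$ with an endpoint at $\theta$ is contained in $I_i$; call it $J$. If $z\leq y^{3/4}\sqrt r$ on $J$, then on $J$ we have
\[
\varphi_r(z/\sqrt r)\geq(y^{3/2}+r^3)^{-2}\geq\frac1{4y^3},
\]
and thus $\Phi_{r,i}\geq1$. Hence on $\{\Phi_{r,i}<1\}$ the path rises within $J$ by at least $(y^{3/4}-x)\sqrt r\geq\frac12y^{3/4}\sqrt r$. By (\ref{incr}) and the reversibility of $\bQ$, this has conditional probability at most $C_p\,y^{3p/4}$. The choice $p=14$ gives (\ref{spike}).
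\end{proof}

\section{Dirichlet forms above an obstacle}

Let $0<\eps<a$, $K_\eps:=\{z\geq\eps\}$ and $\mu^\eps:=\mu(\,\cdot\,|K_\eps)$. By (\ref{ac}), $\mu(K_\eps)\to1$ as $\eps\to0$, and $\mu^\eps$ is proportional to
\[
1_{K_\eps}(z)\,\exp\Big(-c\int_0^1z_\theta^{-2}\,d\theta\Big)\,\bW^1_{a,a}(dz).
\]
We use the following result of \cite{za01} and \cite{za02}, see also \cite{za17}. The Markov process defined by (\ref{refl}) is reversible with respect to $\mu^\eps$. Its semigroup $(P^\eps_t)$ in $L^2(\mu^\eps)$ is associated with the closure of the form
\[
\cE^\eps(F,F):=\frac12\int\|\nabla F\|^2\,d\mu^\eps,\qquad F\in C^1_b(H).
\]

Let $w$ be the stationary version of this process, and let $F$ be in $C_b^1(H)$ or a continuous linear functional. The Lyons--Zheng decomposition, Theorem 5.7.1 in \cite{fot}, states that
\[
F(w_t)-F(w_0)=\tfrac12M_t-\tfrac12(\widehat M_T-\widehat M_{T-t}),\qquad t\leq T.
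\]
Here $M$ is a continuous martingale with bracket $\int_0^t\|\nabla F(w_s)\|^2ds$, and $\widehat M$ is the same functional of the reversed process. The inequalities of Doob and Burkholder yield, with constants independent of $a$ and $\eps$:
\begin{equation}\label{max}
\E\Big[\sup_{t\leq T}F(w_t)^2\Big]\leq C\int\big(F^2+T\,\|\nabla F\|^2\big)\,d\mu^\eps,\qquad F\in C^1_b(H),
\end{equation}
\begin{equation}\label{lin}
\E\big[|\langle w_t-w_s,h\rangle|^p\big]\leq C_p\,\|h\|^p\,|t-s|^{p/2},\qquad h\in H.
\end{equation}

We also need a known Poincar\'e inequality in $L^1$.

\begin{lemma}\label{poinc}
Let $\Gamma$ be a Gaussian measure on a separable Hilbert space, whose covariance has norm at most $\sigma^2$. Let $D$ be a convex Borel set with $\Gamma(D)>0$, and let $\varrho$ be a measure whose density with respect to $\Gamma$ lies on $D$ between $b$ and $Mb$, for some $b>0$. For $F\in C^1_b$ let $F_D$ be the mean of $F$ under $\Gamma(\,\cdot\,|D)$. Then, with a universal constant $C$,
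\[
\int_D|F-F_D|\,d\varrho\leq CM\sigma\int_D\|\nabla F\|\,d\varrho.
\]
\end{lemma}

\begin{proof}
It is enough to consider $\varrho=\Gamma$. Gaussian measures are log-concave \cite{bo}. Therefore the marginal of $\Gamma(\,\cdot\,|D)$ on finitely many eigenvectors of the covariance has a log-concave density with respect to the marginal of $\Gamma$. By \cite{bl} it satisfies the isoperimetric inequality of the Gaussian law with variance $\sigma^2$, and hence the stated inequality. A general $F$ is the limit of its compositions with the projections, and we conclude by dominated convergence.
\end{proof}

With $D=K_\eps$, the lemma shows that only constants have zero energy for $\cE^\eps$. Thus $w$ is ergodic. Our last tool is a deterministic comparison principle.

\begin{lemma}\label{comp}
Suppose that $\eps>0$, or that $\eps=0$ and $c\geq0$. Let $I$ be a compact interval and let $v\geq0$ and $w\geq\eps$ be continuous on $[s,\infty)\times I$, with $cw^{-3}$ locally integrable in the interior. Suppose that, in the interior of this strip,
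\[
\cL v=cv^{-3}+\xi\quad\text{on }\{v>\eps\},\qquad\cL w\geq cw^{-3}+\xi.
\]
If $v\leq w$ at time $s$ and on $[s,\infty)\times\partial I$, then $v\leq w$.
\end{lemma}

\begin{proof}
On the open set $\{v>w\}$ we have $v>\eps$ and $c(v^{-3}-w^{-3})\leq\lambda(v-w)$, where $\lambda=3|c|\eps^{-4}$ in the first case and $\lambda=0$ in the second. So the continuous function $d:=e^{-\lambda t}(v-w)$ satisfies $\cL d\leq0$ in the sense of distributions on $\{d>0\}$. The maximum principle, applied to mollifications of $d$, gives $d\leq0$.
\end{proof}

In particular $u^\eps$ decreases as $\eps\downarrow0$, and it dominates every local solution with smaller or equal initial and boundary values.

\section{Proof of the main results}

We begin with the construction of the solution. The use of (\ref{lin}) to obtain compactness at equilibrium is standard, see e.g. \cite{deo} and \cite{llz}. Deducing pathwise uniqueness from an ordering and an equality of laws is also a classical device, see \cite{gp}.

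\begin{proof}[Proof of Theorem \ref{main1}]
If $a>0$ we set $a_n:=a$ and $X^n:=X$. If $a=0$ we set $a_n:=1/n$. Since $\mu_a$ is increasing and continuous in $a$, on an enlarged probability space we can then find $X^n$ with law $\mu_{a_n}$, jointly independent of $\xi$, such that $X^n\downarrow X$; see \cite{kko}. We choose $\eps_n\downarrow0$, $\eps_n<a_n$, such that $\Omega_n:=\{X^n\in K_{\eps_n}\}$ has probability at least $1-2^{-n}$.

Let $w^n$ solve (\ref{refl}) with data $(\eps_n,a_n,X^n)$. By Lemma \ref{comp}, $w^n$ decreases to a limit $u\geq0$. Conditionally on $\Omega_n$, $w^n$ is the stationary process of section 4. We compare $w^n_t(\theta)$ and $w^n_s(\theta)$ with their averages over an interval of length $|t-s|^{1/2}\leq1$. Then (\ref{space}) and (\ref{lin}) give
\[
\E\big[|w^n_t(\theta)-w^n_s(\theta')|^p\,1_{\Omega_n}\big]\leq C_p\big(|t-s|^{1/4}+|\theta-\theta'|^{1/2}\big)^p.
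\]
By Kolmogorov's criterion and Fatou's lemma, almost surely $u$ is continuous and
\begin{equation}\label{hold}
u_t\text{ is H\"older continuous of order $1/3$ for all }t\geq0.
\end{equation}
By Dini's theorem the convergence is locally uniform. On a compact subset of $\{u>0\}$ we have $w^n>\eps_n$ for large $n$, so the reflection vanishes there and the drift converges. Hence $u$ is a local solution. It is stationary and reversible with marginal $\mu$, because these properties pass to the limit. Lemma \ref{comp} gives $u\leq u^{\eps_n}\leq w^n$, so that $u^\eps\downarrow u$.

Since $w^n\geq u$, stationarity gives
\[
\sup_t\,\E\big[\|w^n_t-u_t\|_{L^1}1_{\Omega_n}\big]\leq\E\big[\|X^n-X\|_{L^1}\big]+C\,\PP(\Omega_n^c)^{1/2}\longrightarrow0.
\]
Consider a bounded functional of the values at finitely many times, Lipschitz for the $L^1$ norm. Its time averages along $w^n$ converge on $\Omega_n$ to a constant. As $n\to\infty$ they approximate its time averages along $u$ in mean, uniformly in the time horizon. Therefore $u$ is ergodic.

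If $v$ is a local solution with $v_0=X$, then $v\leq u^\eps$ for all $\eps$, and so $v\leq u$. If $v_t$ has law $\mu$, then $\E[\langle u_t-v_t,1\rangle]=0$, and (ii) follows by continuity. Applying (ii) to $u_{s+\cdot}$ we see that this process is a fixed function of $u_s$ and of the noise after time $s$. This gives the Markov property and completes (i).

For (iii), fix $0<\eps_0<\min x$. Let $\tilde u$ solve $\cL\tilde u=c(\tilde u\vee\eps_0)^{-3}+\xi$ with $\tilde u_0=x$, and let $\tau>0$ be the first time at which $\tilde u$ reaches $\eps_0$. Up to $\tau$ we have $u^\eps=\tilde u$ for all $\eps\leq\eps_0$. At a time $s>0$ the law of the solution of the linear equation is equivalent to $\bW^1_{a,a}$, and by Girsanov's theorem so is the law of $\tilde u_s$. By (\ref{ac}), the law of $\tilde u_s$ on $\{\tau>s\}$ is then absolutely continuous with respect to $\mu$. Hence every almost sure property of the family $(u^\eps)$ at equilibrium holds for $(u^\eps_{s+\cdot})_{\eps\leq\eps_0}$ on $\{\tau>s\}$. Letting $s\downarrow0$ we obtain the convergence, and Lemma \ref{comp} gives the maximality.
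\end{proof}

The set $\cT_k$ is a countable union of sets of the form
\[
\cT(I_1,\dots,I_k):=\Big\{t>0:\ \min_{I_i}u_t=0,\ i=1,\dots,k\Big\},
\]
with $I_1,\dots,I_k$ as in section 3. We fix such intervals and write $\cT$ for this set. Theorem \ref{main2} will follow from two statements about the stationary solution.

\begin{proposition}\label{upper}
Let $a\geq0$. Almost surely, $\cT=\emptyset$ if $\beta\geq1$, and $\dim\cT\leq1-\beta$ if $\beta<1$.
\end{proposition}

\begin{proposition}\label{lower}
Let $a>0$ and $\beta<1$. Almost surely, $\dim\cT\geq1-\beta$.
\end{proposition}

The second one rests on the next estimate, which resembles the main estimate of \cite{za05} and is proved in section 6.

\begin{lemma}\label{key}
Let $a>0$ and $\beta<\beta'<1$. There exist a constant $C$ and a sequence $\ell_n\to0$ with the following property. For every $n$ there are $\eps=\eps(n)\in(0,a)$, with $\mu(K_\eps)\geq1/2$, and a bounded Borel function $G_n\geq0$, such that $G_n(z)=0$ unless $\min_{I_i}z\leq\ell_n$ for all $i$, and
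\begin{equation}\label{dec}
\int G_n\,d\mu^\eps\geq\frac12,\qquad
\|P^\eps_tG_n\|^2_{L^2(\mu^\eps)}\leq\frac C{t^{\beta'}},\quad t\in(0,1].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{upper}]
Passing to the limit along $w^n$, we see that (\ref{max}) holds for $u$ and $\mu$. By (\ref{hold}) and Proposition \ref{test}, almost surely every $t\in\cT$ satisfies $F_r(u_t)=1$ for all small $r$.

Let $\beta<1$. By (\ref{max}) and (\ref{energy}), the probability that $F_r(u_t)=1$ for some $t$ in a given interval of length $r^2$ is at most $Cr^{2\beta}$. Cover $[0,T]$ by consecutive intervals of this length, and let $N_r$ be the number of those in which this happens. For $d>1-\beta$ we have $\E\sum_rN_r\,r^{2d}<\infty$, where the sum is over small dyadic $r$. Every point of $\cT\cap[0,T]$ belongs to infinitely many of the intervals so counted. Hence this set has zero $d$-dimensional Hausdorff measure.

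Let $\beta\geq1$. We pass from bounded to vanishing energy by convexity, as is done for particle systems in \cite{rs}. By (\ref{energy}) the pairs $(F_r,\nabla F_r)$ are bounded in $L^2(\mu;\mathbb R\times H)$. They vanish outside $\{\min_{I_1}z<\sqrt r\}$, whose measure tends to $0$. So they converge weakly to $0$. By Mazur's lemma there are finite convex combinations $\bar F_n$ of the $F_r$, $r\leq1/n$, such that
\[
\int\big(\bar F_n^2+\|\nabla\bar F_n\|^2\big)\,d\mu\longrightarrow0.
\]
By (\ref{max}), $\sup_{t\leq T}\bar F_n(u_t)\to0$ in probability. On the event $\{\cT\cap[0,T]\ne\emptyset\}$ this supremum equals $1$ for all large $n$. So this event is negligible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Fix $0<d<1-\beta$ and $\beta'\in(\beta,1-d)$. With $\eps=\eps(n)$ and $G_n$ from Lemma \ref{key}, we define random measures on $[1,2]$:
\[
\sigma_n(dt):=1_{(X\in K_\eps)}\,G_n(u^\eps_t)\,dt.
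\]
Given $X\in K_\eps$, the process $u^\eps$ is stationary and reversible. Hence $\E[\sigma_n([1,2])]\geq1/4$, and by (\ref{dec})
\[
\E\iint\frac{\sigma_n(ds)\,\sigma_n(dt)}{|t-s|^d}
\leq\int_1^2\!\!\int_1^2\frac{\|P^\eps_{|t-s|/2}G_n\|^2_{L^2(\mu^\eps)}}{|t-s|^d}\,ds\,dt\leq C.
\]
This $d$-energy dominates the square of the total mass. By the inequalities of Paley--Zygmund and Markov there are $b,M>0$, independent of $n$, such that with probability at least $b$ the measure $\sigma_n$ has mass at least $1/8$ and energy at most $M$. With probability at least $b$ this occurs for infinitely many $n$. A subsequence then converges weakly to a non-zero measure $\sigma$ with finite energy.

Since $u\leq u^\eps$, the measure $\sigma_n$ is carried by the closed set of times at which $\min_{I_i}u_t\leq\ell_n$ for all $i$. Hence $\sigma$ is carried by $\cT$, and Frostman's criterion gives $\PP(\dim(\cT\cap[1,2])\geq d)\geq b$. By ergodicity, $\dim\cT\geq d$ almost surely.
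\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For the stationary solution with $a>0$ the result follows from Propositions \ref{upper} and \ref{lower}. If $a=0$, we couple $X$ with $X'\geq X$ of law $\mu_1$. By Lemma \ref{comp}, $u$ is below the solution $u'$ starting from $X'$. The zeros of $u'$ are then zeros of $u$, and this gives the missing lower bound. The case of Theorem \ref{main1} (iii) follows from the absolute continuity established in its proof, since there are no zeros before $\tau$.

Let now $\delta\geq3$ and let $u$ be the classical solution starting from $x$. Take $a'>\max x$, and let $u'$ be the stationary solution with boundary value $a'$. The event $\{u'_0\geq x\}$ has positive probability and is independent of $u$. On it we have $u\leq u'$. This proves the lower bounds.

For the upper bounds we use stationary solutions on subintervals, with zero boundary values. These are obtained from the case of $[0,1]$ by scaling. We first check the known fact that, for every $s>0$, almost surely $u_s>0$ on $(0,1)$. Let $I\subset[0,1]$ have length $l\leq\sqrt s$, let $v$ be the stationary solution of dimension $3$ on $I$, and let $(S_t)$ be the Dirichlet heat semigroup of $I$. Lemma \ref{comp} with $c=0$ gives $v_s\leq u_s+S_sv_0$, and
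\[
\max_IS_sv_0\leq Ce^{-\pi^2s/2l^2}\max_Iv_0.
\]
So a zero of $u_s$ in the middle third of $I$ forces one of two events: either $\max v_0\geq e^{s/l^2}\sqrt l$, or $v_s\leq Ce^{-3s/l^2}\sqrt l$ somewhere in this middle third. By (\ref{prod}), Lemma \ref{occ} and scaling, their probability is at most $Ce^{-s/l^2}$. A compact subset of $(0,1)$ is covered by $O(1/l)$ middle thirds, and we let $l\to0$.

Fix finally $s>0$, $b>0$ and a closed interval $I\subset(0,1)$. Let $v$ be the stationary solution of dimension $\delta$ on $[s,\infty)\times I$, with $v_s$ independent of $\xi$. The event $\{\max v_s\leq b\}$ has positive probability and is independent of $u$. On its intersection with $\{\min_Iu_s\geq b\}$, Lemma \ref{comp} gives $v\leq u$ on $[s,\infty)\times I$. Therefore, almost surely on $\{\min_Iu_s\geq b\}$, Proposition \ref{upper} applies to the zeros of $u$ in the interior of this strip. We conclude by letting $s$, $b$ and the endpoints of $I$ run over rational values.
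\end{proof}

\section{The main estimate}

In this section we prove Lemma \ref{key}. We start from a path with $k$ prescribed zeros, and we replace it by a positive path within distance $r$ of each zero. This gives a measure for each scale $r$. Two consecutive measures differ only inside $k$ windows, and there they live on a convex set on which the weight in (\ref{ac}) has a small oscillation. So Lemma \ref{poinc} applies, although for $\delta<3$ this weight is not log-concave.

\medskip\noindent
{\bf Proof of Lemma \ref{key}.}
We choose $\delta'>\delta$ such that
\[
\beta'':=\beta+\frac k2(\delta'-\delta)<\beta',
\]
and $q\in(2,\delta')$. We write $p'$ and $c'$ for the objects of dimension $\delta'$. Notice that $c'>c$. We fix $r_0\leq1/8$ such that the gaps $g_0,\dots,g_k$ exceed $4r_0$, and we set
\[
r_j:=8^{-j}r_0,\qquad L_j:=A\Big(\frac{j+3}{\ln(j+3)}\Big)^{1/2},\qquad\ell_j:=2L_j\sqrt{r_j},
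\]
where $A\geq3$ is chosen below. Then $L_j\leq L_{j+1}\leq2L_j$, $\ell_j\downarrow0$ and $\sum_jL_j^{-q}<\infty$. We denote by $M_j$ any factor of the form $\exp(CL_j^2)$. Since $L_j^2=o(j)$, we have
\begin{equation}\label{subp}
M_j\leq C_b\,r_j^{-b}\qquad\text{for every }b>0.
\end{equation}
All constants are independent of $j$ and $n$.

\medskip\noindent
{\bf Construction of the measures.}
For $\theta=(\theta_1,\dots,\theta_k)\in I_1\times\dots\times I_k$ we set
\[
B_j:=\bigcup_{i=1}^k(\theta_i-r_j,\theta_i+r_j),\qquad R_j:=\overline{B_j}\setminus B_{j+1}.
\]
Let $\pi_\theta$ be the law of the concatenation of $k+1$ independent Bessel bridges of dimension $\delta'$, equal to $a$ at $0$ and $1$ and to $0$ at each $\theta_i$. We consider the conditions
\begin{equation}\label{good}
\max_{R_j}z\leq L_j\sqrt{r_j},\qquad
\min_{\partial B_j}z\geq\frac{\sqrt{r_j}}{L_j},\qquad
\int_{R_j}z^{-2}\leq L_j^2.
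\end{equation}

A point $s\in R_j$ is at distance between $r_j/16$ and $r_j$ from the nearest zero. By (\ref{heat}), the density of $z_s$ with respect to $y^{\delta'-1}dy$ is at most $Cr_j^{-\delta'/2}$. So $\sqrt{r_j}/z_s$ is bounded in $L^q(\pi_\theta)$, and by Minkowski's inequality $\int_{R_j}z^{-2}$ is bounded in $L^{q/2}(\pi_\theta)$. Within distance $r_j$ of a zero, each bridge has a bounded density with respect to a Bessel process started from this zero, to which (\ref{incr}) applies. Therefore
\begin{equation}\label{fail}
\pi_\theta\big(\text{(\ref{good}) fails}\big)\leq CL_j^{-q},
\end{equation}
with $C$ independent of $A$. We fix $A$ such that these bounds sum to at most $1/4$.

Now fix $n$. Under $\pi_\theta$ the path is positive outside $B_n$. Hence we can choose $\eps<\min\{a,\sqrt{r_n}/(2L_n)\}$ such that $\mu(K_\eps)\geq1/2$ and such that the event
\[
\Lambda_\theta:=\{\text{(\ref{good}) holds for all }j\leq n,\ \ z\geq\eps\text{ outside }B_n\}
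\]
has $\pi_\theta$-probability at least $1/2$ on average over $\theta$.

For $j\leq n$ we define a measure $\nu_{j,\theta}$ as follows. We draw $z$ from the restriction of $\pi_\theta$ to $\Lambda_\theta$, and we keep it outside $B_j$. On each component of $B_j$ we replace it by an independent Brownian bridge with the same endpoints, conditioned to stay in the corridor
\[
\big[\sqrt{r_j}/(2L_j),\ \ell_j\big].
\]
By (\ref{good}) and the reflection principle, the conditioning event has probability at least
\begin{equation}\label{corr}
1-e^{-1/(4L_j^2)}-e^{-L_j^2}\geq\frac1{16L_j^2}.
\end{equation}
Let $\nu_j$ be the average of $\nu_{j,\theta}$ over $\theta$. All $\nu_j$ are carried by $K_\eps$ and have mass at least $1/2$.

\medskip\noindent
{\bf Estimate of the densities.}
We write $r=r_j$. Let $J$ be a component of the complement of $B_j$ lying between two zeros at distance $l$, and let $x,y$ be the values of $z$ at the ends of $J$. By (\ref{ac}), the law of $z$ on $J$ under $\pi_\theta$ is
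\begin{equation}\label{gap}
\frac{\psi_r(x)\,\psi_r(y)}{p'_l(0,0)}\ 1_{(\min_Jz>0)}\,e^{-c'\int_Jz^{-2}}\
\gamma_{|J|}(x-y)\,dx\,dy\,\bW^{|J|}_{x,y}(dz),
\end{equation}
where, by (\ref{heat}),
\[
\psi_r(x):=x^{\frac{\delta'-1}2}p'_r(0,x)\leq Cr^{-\frac{\delta'+1}4}.
\]
On the two outer components the same formula holds with one end fixed at $a$, a single factor $\psi_r$ and a bounded normalization. On a component of $B_j$, the conditioned bridge has density at most $M_j\sqrt r$ with respect to $\gamma_{2r}(x-y)\bW^{2r}_{x,y}$, by (\ref{corr}). Multiplying these factors we obtain
\[
\frac{d\nu_{j,\theta}}{d\bW^1_{a,a}}\leq M_j\,r^{-k\delta'/2}\exp\Big(-c'\int_{[0,1]\setminus B_j}z^{-2}\Big).
\]
We divide by the density (\ref{ac}) of $\mu$. We have $c'>c$, and $\int_{B_j}z^{-2}\leq8kL_j^2$ in the corridor. Hence
\begin{equation}\label{dens}
\nu_{j,\theta}(dz)\leq M_j\,r_j^{-k\delta'/2}\,\prod_{i=1}^k1_{(z_{\theta_i}\leq\ell_j)}\ \mu(dz).
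\end{equation}
Set $T_i:=\int_{I_i}1_{(z_s\leq\ell_j)}\,ds$. By (\ref{prod}) and Lemma \ref{occ}:
\begin{equation}\label{mom}
\Big\|\prod_{i}T_i\Big\|_{L^2(\mu)}+\sum_i\Big\|\sqrt{r_jT_i}\,\prod_{i'\ne i}T_{i'}\Big\|_{L^2(\mu)}\leq M_j\,r_j^{k(\delta+2)/4}.
\end{equation}
Let $f_j:=d\nu_j/d\mu^\eps$. We average (\ref{dens}) over $\theta$, and we note that $k\delta'/2-k(\delta+2)/4=\beta''$. By (\ref{mom}) and (\ref{subp}):
\begin{equation}\label{l2}
\|f_j\|_{L^2(\mu^\eps)}\leq M_j\,r_j^{-\beta''}\leq Cr_j^{-\beta'}.
\end{equation}

\medskip\noindent
{\bf Estimate of the increments.}
Let $j<n$. The measures $\nu_{j,\theta}$ and $\nu_{j+1,\theta}$ have the same marginal outside $B_j$. By (\ref{good}), both are carried by
\[
D:=\Big\{z\in K_\eps:\ \max_{\overline{B_j}}z\leq\ell_j,\quad\int_{B_j}z^{-2}\leq33\,k\,L_j^2\Big\}.
\]
This set is convex, because $y\mapsto y^{-2}$ is convex on $(0,\infty)$.

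We condition $\mu$ on the path $\omega$ outside $B_j$. Let $\Gamma$ be the corresponding law of $k$ independent Brownian bridges in $L^2(B_j)$. Its covariance has norm $(2r_j/\pi)^2$. By (\ref{ac}), on the section of $D$ at $\omega$ the density of $\mu(\,\cdot\,|\omega)$ with respect to $\Gamma$ varies by a factor at most $M_j$. For $F\in C^1_b(H)$ let $F_D(\omega)$ be the mean appearing in Lemma \ref{poinc}, and $0$ if the section is negligible. Since $F_D$ has the same integral under the two measures, (\ref{dens}) and Lemma \ref{poinc} give
\begin{align*}
\Big|\int F\,d(\nu_{j+1,\theta}-\nu_{j,\theta})\Big|
&\leq M_j\,r_j^{-k\delta'/2}\int_D|F-F_D|\,d\mu\\
&\leq M_j\,r_j^{1-k\delta'/2}\int_{K_\eps}\|\nabla F\|_{L^2(B_j)}\prod_{i=1}^k1_{(z_{\theta_i}\leq\ell_j)}\,d\mu.
\end{align*}
We bound the norm in $L^2(B_j)$ by the sum of the norms on the $k$ windows, and we average over $\theta$. By the Cauchy--Schwarz inequality,
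\[
\int_{I_i}1_{(z_s\leq\ell_j)}\,\|\nabla F\|_{L^2(s-r_j,s+r_j)}\,ds\leq\sqrt{2r_jT_i}\ \|\nabla F\|.
\]
A second application of the same inequality, together with (\ref{mom}) and (\ref{subp}), yields
\[
\Big|\int F\,(f_{j+1}-f_j)\,d\mu^\eps\Big|\leq Cr_j^{1-\beta'}\,\cE^\eps(F,F)^{1/2}.
\]
Since $\beta'<1$ we can sum over the scales. For all $j\leq n$:
\begin{equation}\label{dual}
\Big|\int F\,(f_n-f_j)\,d\mu^\eps\Big|\leq Cr_j^{1-\beta'}\,\cE^\eps(F,F)^{1/2}.
\end{equation}
By density this holds for every $F$ in the domain of $\cE^\eps$.

\medskip\noindent
{\bf Conclusion.}
We set $G_n:=f_n$. Its integral is at least $1/2$. By (\ref{dens}) it has a bounded version which vanishes unless $\min_{I_i}z\leq\ell_n$ for all $i$. By the spectral theorem, $\cE^\eps(P^\eps_tF,P^\eps_tF)\leq t^{-1}\|F\|^2_{L^2(\mu^\eps)}$. Hence (\ref{l2}), (\ref{dual}) and duality give
\[
\|P^\eps_tG_n\|_{L^2(\mu^\eps)}\leq Cr_j^{-\beta'}\big(1+r_j\,t^{-1/2}\big),\qquad j\leq n.
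\]
If $r_n\leq\sqrt t$, we take the first $j$ with $r_j\leq\sqrt t$. Then $r_j\geq r_0\sqrt t$ and we obtain (\ref{dec}). If $r_n>\sqrt t$, then (\ref{dec}) follows from (\ref{l2}) with $j=n$. \qed

\section{The case $\delta=2$}

We prove Theorem \ref{main3} by letting the number of zeros in section 6 grow slowly with the scale. As in the proof of Theorem \ref{main2}, it is enough to consider the stationary solution with $a>0$.

We keep $r_j$, $L_j$ and $\ell_j$, with $r_0=1/16$. Given integers $1\leq j_1<j_2<\dots$, to be chosen, we set
\[
\rho_i:=r_{j_i},\quad I_i:=\Big[\frac12+3\rho_i,\frac12+4\rho_i\Big]\quad(i\geq1),\qquad
\delta_i:=2+2^{-i-2}\quad(i\geq0).
\]
Fix $n\geq j_1$ and let $N$ be the number of $i$ with $j_i\leq n$. For $\theta\in I_1\times\dots\times I_N$ we prescribe zeros at
\[
\theta_1>\dots>\theta_N>\theta_{N+1}:=1/2.
\]
Under $\pi_\theta$, the bridge on $[\theta_{i+1},\theta_i]$ now has dimension $\delta_i$, and the two outer bridges have dimension $\delta_0$.

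Let $k_j$ be the number of $i\leq N$ with $j_i\leq j$. We let $B_j$ be the union of the open intervals of radius $r_j$ centered at $1/2$ and at $\theta_1,\dots,\theta_{k_j}$. These intervals are disjoint and $B_{j+1}\subset B_j$. The remaining zeros lie in $[\frac12,\frac12+\frac{r_j}2]$. With these changes we define $R_j$, $\Lambda_\theta$, $\eps$, $\nu_j$, $f_j$ and $T_i$ as in section 6.

\medskip\noindent
{\bf Choice of the scales.}
The set $R_j$ meets only bridges of dimension at least $\delta_k$, where $k=k_{j+1}$. Its points are still at distance between $r_j/16$ and $r_j$ from the nearest zero. On a bridge of length $l$ between two zeros, $z_s$ is $\sqrt{s(l-s)/l}$ times a chi variable, and the path seen from either end is dominated by a Bessel process started at $0$. So the proof of (\ref{fail}) gives the bound $C_kL_j^{-q_k}$, where $q_k\in(2,\delta_k)$ and $C_k$ do not depend on $A$, on $n$ or on the sequence $(j_i)$. We choose first $A$, and then $(j_i)$, such that
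\[
\sum_{j\geq0}C_0L_j^{-q_0}\leq\frac18,\qquad
\sum_{j\geq j_k-1}C_kL_j^{-q_k}\leq2^{-k-3},\qquad j_k\geq e^{k^2}\quad(k\geq1).
\]
Then the failure probabilities again sum to at most $1/4$. We now denote by $M_j$ any factor $\exp(C(k_j+1)L_j^2)$. Since $k_j\leq\sqrt{\ln(j+1)}$, the bound (\ref{subp}) remains true.

\medskip\noindent
{\bf The two estimates.}
Let now $k=k_j$. The complement of $B_j$ has $k+2$ components, and each lies in a single bridge. Their $2(k+1)$ inner ends are at distance between $r_j/2$ and $r_j$ from the nearest zero. In (\ref{gap}), an end in a bridge of dimension $\delta_i$ thus contributes at most $Cr_j^{-(\delta_i+1)/4}$. The normalization of the bridge on $[\theta_{i+1},\theta_i]$ contributes at most $C\rho_i$, by (\ref{heat}). All $c_{\delta_i}$ exceed $c_2$, and $\sum_i(\delta_i-2)=1/2$. Therefore (\ref{dens}) becomes
\[
\nu_{j,\theta}(dz)\leq M_j\,r_j^{-k-5/4}\,1_{(z_{1/2}\leq\ell_j)}\prod_{i=1}^k\Big(\rho_i\,1_{(z_{\theta_i}\leq\ell_j)}\Big)\,\mu(dz).
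\]
The same bound holds for $\nu_{j+1,\theta}$. Indeed, if $k_{j+1}=k+1$, the additional factor is $\rho_{k+1}/r_{j+1}=1$. When we average over $\theta$, the factors $\rho_i$ cancel with $1/|I_i|$.

We apply (\ref{prod}) to $\{1/2\},I_k,\dots,I_1$. The gap to the left of $I_i$ is at least $\rho_i$ and costs $C/\rho_i$. This cancels with the factor $|I_i|$ in Lemma \ref{occ}. Hence, after multiplication by $1_{(z_{1/2}\leq\ell_j)}$, the functions in (\ref{mom}) have norm at most $M_j\,r_j^{k+1/2}$ in $L^2(\mu)$.

In the definition of $D$ we replace $k$ by $k+2$. The constant of Lemma \ref{poinc} does not depend on the number of windows. On the central window we bound the norm of the gradient simply by $\|\nabla F\|$. We obtain
\[
\|f_j\|_{L^2(\mu^\eps)}\leq M_j\,r_j^{-3/4},\qquad
\Big|\int F\,(f_{j+1}-f_j)\,d\mu^\eps\Big|\leq M_j\,r_j^{1/4}\,\cE^\eps(F,F)^{1/2}.
\]

By the last step of section 6, $G_n:=f_n$ satisfies (\ref{dec}) for every $\beta'\in(3/4,1)$. It vanishes unless $\min_{I_i}z\leq\ell_n$ for all $i$ with $j_i\leq n$. The measure $\sigma$ constructed in the proof of Proposition \ref{lower} is therefore carried by times at which $u_t$ has a zero in every $I_i$, $i\geq1$. Such times exist in $[1,2]$ with positive probability, and by ergodicity they exist almost surely. This proves Theorem \ref{main3}. \qed

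\end{document}
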